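\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Rectifiability of singular sets]{Singular sets of planar optimal transport maps are rectifiable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the singular set of the optimal transport map onto a smooth, possibly nonconvex, planar domain is rectifiable, has locally finite length, and consists of jump points up to a set of length zero. This settles the rectifiability conjecture for smooth data in two dimensions. For general smooth costs, the conclusion fails in every dimension $n\ge2$.
\end{abstract}
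\maketitle

\section{Introduction}

Our main result is

\begin{theorem}
Let $\Omega,\Lambda\subset\R^2$ be bounded open sets, with $\Lambda$ of class $C^3$, and let $f,g\in C^3(\R^2)$ be positive, with $\int_\Omega f=\int_\Lambda g$. Let $u$ be a convex function whose gradient pushes $f1_\Omega\,dx$ forward to $g1_\Lambda\,dy$. Denote by $\Sigma$ the set of points of $\Omega$ having no neighborhood on which $u$ is $C^2$, and by $J\subset\Sigma$ the set of points where $u$ is not differentiable.

i) Every compact subset of $\Sigma$ is covered by finitely many curves of finite length. In particular, $\Sigma$ is rectifiable and has locally finite $\Hm^1$ measure in $\Omega$.

ii) $\Hm^1(\Sigma\setminus J)=0$. If $x\in\Sigma\setminus J$, then $\nabla u(x)$ is a point of $\partial\Lambda$ at which the curvature is strictly negative.

iii) If $\Omega$ is uniformly convex with $C^2$ boundary, then the inverse of $\nabla u$ extends continuously to $\overline\Lambda$ and has bounded variation along $\partial\Lambda$. In this case $\Hm^1(\Sigma)<\infty$.
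\end{theorem}

The map $\nabla u$ is Brenier's optimal map [B] for the quadratic cost, and $u$ is a weak solution of
\begin{equation}
g(\nabla u)\det D^2u=f .
\end{equation}
Warren [W] showed that for constant $f$ and $g$, the gradient graph of a smooth convex solution is calibrated in the pseudo-Euclidean space $(\R^n\times\R^n,dxdy)$, and so maximizes volume for its own boundary. Kim, McCann and Warren [KMW] extended this to general densities and costs. In a transport problem, however, the boundary of the graph is not prescribed. When $\Lambda$ is not convex the graph can tear, and acquire a free boundary over the interior of $\Omega$. The set $\Sigma$ is the projection of this free boundary, and we prove that the free boundary is rectifiable. In case iii), the rotation $(x,y)\mapsto x+y$ is a bi-Lipschitz map of the graph onto an open set bounded by finitely many rectifiable Jordan curves, so the calibrated graph is an integral current.

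\bigskip

Caffarelli [C] proved that $\Sigma$ is empty when $\Lambda$ is convex, and that it need not be empty otherwise. Figalli [F1] for $n=2$, and Figalli and Kim [FK] for all $n$, showed that $\Sigma$ has Lebesgue measure zero. De Philippis and Figalli [DF] extended this to general costs. It has been conjectured (see [G, \S4]) that $\Sigma$ has the same structure as the non-differentiability set of a convex function, which is countably $(n-1)$-rectifiable. The closest result to ours is the recent theorem of Chen, Li, Li, Liu and Wu [CLLLW], that for smooth data $\Sigma$ has Hausdorff dimension at most $n-1$.

In the plane, Yu [Y] and Figalli [F1] described the jump set $J$ as a countable union of $C^1$ arcs and points. The set $\Sigma$ is the \emph{closure} of $J$. Neither this description nor the dimension bound excludes a tree of infinite length, whose ends form an unrectifiable set. Finer information has been available for special targets, such as polygons [CLL] and separated convex pieces [KM], [CL]. For other work on nonconvex domains, see [AC], [MR], [McR] and [RS].

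\bigskip

The cost in Theorem 1.1 cannot be replaced by an arbitrary smooth cost satisfying the hypotheses of [DF].

\begin{theorem}
For each $n\ge2$ there are a smooth bounded convex domain $\Omega\subset\R^n$ and a cost $c\in C^\infty(\R^n\times\R^n)$ with the following properties. The maps $y\mapsto D_xc(x,y)$ and $x\mapsto D_yc(x,y)$ are diffeomorphisms. The optimal map from $1_\Omega\,dx$ to itself is a homeomorphism, and the set on which it is not differentiable is not $\sigma$-finite for $\Hm^{n-1}$.
\end{theorem}

We do not resolve the conjecture for the quadratic cost when $n\ge3$.

\bigskip

The points of $J$ correspond to chords of $\partial\Lambda$ lying outside $\Lambda$, and the problem is to count the short ones. After some background in section 2, we show in section 3 that short chords accumulate only where $\partial\Lambda$ is strictly concave. The main estimate is in section 4. After the classical partial Legendre transform, and for unit densities, the height $w$ above $\partial\Lambda=\{y_2=\varphi(y_1)\}$ solves the two-phase equation
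$$ (w_+)_{tt}+w_{ss}=-\varphi''(s). $$
On each short chord $w_s$ has a nondegenerate zero, and Kato's inequality [K] for $w_s$ counts these zeros. This resembles the perimeter estimate of Brezis and Kinderlehrer [BK] for the obstacle problem. We prove Theorem 1.1 in section 5. In section 6 we prove Theorem 1.2, and show that the length of $\Sigma$ is not controlled by the $C^{1,\alpha}$ geometry of $\Lambda$.

\section{Background}

We write $|E|$ for Lebesgue measure and $\nu$ for the inward unit normal of $\Lambda$. The curvature of the boundary of a disk is positive. As usual, we take $u$ to be defined on all of $\R^2$, with $\nabla u\in\overline\Lambda$ almost everywhere. Then each subdifferential $\partial u(x)$ meets $\overline\Lambda$ and lies in the convex hull of $\overline\Lambda$. We use two standard results, for which see [C] and [F2].

\medskip

(A) (Alexandrov, Heinz) If the Monge-Amp\`ere measure $E\mapsto|\partial u(E)|$ of a convex function of two variables is at least a positive multiple of Lebesgue measure on an open set, then the function is strictly convex there.

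\medskip

(B) (Caffarelli) Let $D$ be bounded, open and convex. Let $v$ be convex on $\R^2$, with all subgradients in $\overline D$, and suppose $\nabla v$ pushes a bounded, compactly supported density $\rho$ forward to $f1_D$. Then $f(\nabla v)\det D^2v=\rho$ in the sense of Alexandrov. On any open set where $\rho$ is positive and $C^3$, the function $v$ is strictly convex by (A), and is then of class $C^4$.

\medskip

The Monge-Amp\`ere measure of $u$ is at least $f/\sup_\Lambda g$ in $\Omega$, so $u$ is strictly convex there. We fix a uniformly convex $C^2$ domain $D$ and set
$$ v(y)=\max_{x\in\overline D}\,\bigl(x\cdot y-u(x)\bigr). $$
Two choices of $D$ will be treated together, each with an open set $G\subset\R^2$:
\begin{itemize}
\item $D$ is a disk with $\overline D\subset\Omega$, and $G=\{y:\nabla v(y)\in D\}$;
\item $D=\Omega$ is as in Theorem 1.1 iii), and $G=\R^2$.
\end{itemize}
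In both cases the maximizer is unique, so $v\in C^1(\R^2)$ and the maximizer is $\nabla v(y)$. For $x\in D$ we have $\partial u(x)=\{\nabla v=x\}$.

Let $\rho\le g1_\Lambda$ be the density of the image of $f1_D$ under $\nabla u$. Then $\nabla v$ pushes $\rho$ forward to $f1_D$. Moreover $\rho=g1_\Lambda$ on $G$. Indeed, in the first case, strict convexity shows that a point of $G$ is a subgradient of $u$ at exactly one point, which lies in $D$. By (B), $v$ is $C^4$ and solves $f(\nabla v)\det D^2v=g$ in $\Lambda\cap G$.

We call a nonempty set $F=\{\nabla v=x_0\}$ a \emph{facet}. Facets are closed, convex and pairwise disjoint, and $v$ is affine on each of them. Any segment on which $v$ is affine lies in a facet. A facet which meets $G$ is contained in $G$. If a facet $F\subset G$ is not a single point, then it is disjoint from $\Lambda$, and therefore
\begin{equation}
(y-z)\cdot\nu(y)\ge0\qquad\text{for } y\in F\cap\partial\Lambda,\ z\in F,
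\end{equation}
with strict inequality when $z$ is an interior point of $F$.

\begin{lemma}
A point $x\in D$ lies in $\Sigma$ if and only if $x=\nabla v(y)$ for some $y\in\partial\Lambda$. The set $\Sigma$ is the closure of $J$ in $\Omega$.
\end{lemma}

\begin{proof}
If $\partial u(x)$ misses $\partial\Lambda$, then it contains a point of $\Lambda\cap G$. Near that point $\nabla v$ is a $C^3$ diffeomorphism, so $x\notin\Sigma$. Conversely, suppose $x$ has a neighborhood disjoint from $J$. There $\nabla u$ is continuous and injective, hence open. Its image lies in $\overline\Lambda$, and so in $\Lambda$. Thus $\partial u(x)$ misses $\partial\Lambda$.
\end{proof}

We will differentiate the equation only after filling the complement of $\Lambda$ with a small density.

\begin{lemma}
Let $U\Subset G$ be open, and let $\theta_\e\in C^3(U)$ satisfy $0<\theta_\e\le1$ and $\theta_\e\to1_\Lambda$ almost everywhere in $U$ as $\e\to0$. There are convex functions $v_\e\in C^1(\R^2)\cap C^4(U)$ and constants $c_\e\to1$ such that $v_\e\to v$ in $C^1_{loc}(\R^2)$ and
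\begin{equation}
f(\nabla v_\e)\det D^2v_\e=c_\e\theta_\e\,g\qquad\text{in } U.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho_\e=c_\e(\theta_\e g1_U+\rho1_{\R^2\setminus U})$, where $c_\e$ is chosen so that $\int\rho_\e=\int\rho$. Then $\rho_\e\to\rho$ in $L^1$. Let $u_\e$ be the Brenier potential from $f1_D$ to $\rho_\e$ which agrees with $u$ at a fixed point of $D$. These functions are uniformly Lipschitz, and the gradient of any limit pushes $f1_D$ forward to $\rho$. By uniqueness of the Brenier map, $u_\e\to u$ uniformly on $\overline D$. Define $v_\e$ from $u_\e$ as $v$ was defined from $u$. Then $v_\e\to v$ uniformly, and the gradients converge locally uniformly, because all of these functions are convex and $C^1$. The rest follows from (B).
\end{proof}

\section{Short chords}

In this section we prove

\begin{proposition}
Suppose $y_0\in\partial\Lambda\cap G$ is a point of nonnegative curvature. Then $\nabla v$ is injective on a neighborhood of $y_0$ in $\partial\Lambda$.
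\end{proposition}

The proof requires an auxiliary H\"older estimate for $\nabla v$, with exponent exactly $1/2$. This is the exponent of the radial map from an annulus onto a disk. We reach it in two passes, first obtaining the exponent $1/3$.

Let $q\in\{3,4\}$ and $\alpha=1/(q-1)$. For $\xi\in\overline D$ put
$$ V_\xi(y)=v(y)-\xi\cdot y+u(\xi)\ge0 . $$
If $v$ is $C^{1,\alpha}$ near a compact set, then on a neighborhood of that set
\begin{equation}
|\nabla V_\xi|^q\le CV_\xi\qquad\text{for all }\xi\in\overline D .
\end{equation}
To see this, move a distance $c|\nabla V_\xi|^{1/\alpha}$ in the direction $-\nabla V_\xi$ and use $V_\xi\ge0$.

Inequality (3.1) also holds on $\partial B_R$ whenever $\overline\Lambda\subset B_{R-1}$. Indeed, if $|y|=R$ then $x=\nabla v(y)$ lies on $\partial D$, and $y=y'+\lambda\mathbf n$, where $y'\in\partial u(x)$, $\lambda\ge1$, and $\mathbf n$ is the outward normal of $D$ at $x$. By uniform convexity of $D$,
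$$ V_\xi(y)=y\cdot(x-\xi)-u(x)+u(\xi)\ge\lambda\,\mathbf n\cdot(x-\xi)\ge c|x-\xi|^2=c|\nabla V_\xi(y)|^2, $$
and $|\nabla V_\xi|$ is bounded by the diameter of $D$.

\begin{lemma}
Let $q=4$, or let $q=3$ and assume $v\in C^{1,1/3}_{loc}(G)$. Let $\overline\Lambda\subset B_{R-1}$, let $F=\{\nabla v=x_0\}\subset G$ be a facet, and put $F_R=F\cap\overline B_R$. Let $S=\{a<y_1<b\}$ be a strip, in some orthonormal coordinates. Suppose that $v$ is $C^{1,\alpha}$ near $F_R\cap\{y_1=b\}$, and that for some $p\in\R^2$,
\begin{equation}
(y-p)\cdot\nu(y)>0\qquad\text{for all } y\in F\cap\overline S\cap\partial\Lambda .
\end{equation}
Then $v$ is $C^{1,\alpha}$ near each point of $F\cap S\cap B_R$.
\end{lemma}

\begin{proof}
Let $O=\{y\in S\cap B_R:\operatorname{dist}(y,F_R)<r\}$, with $r$ small, and let $\ell=y_1-a$. For $\zeta\le0$ let $\psi(\zeta)=0$, and for $\zeta>0$ let
$$ \psi(\zeta)=\zeta^4\quad\text{if } q=4,\qquad\qquad \psi(\zeta)=\zeta^3+\zeta^{7/2}\quad\text{if } q=3 . $$
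We claim that there is $M\ge1$ such that for all $\xi\in\overline D$ near $x_0$,
\begin{equation}
\ell\,\psi\bigl((y-p)\cdot\nabla V_\xi-V_\xi\bigr)\le MV_\xi\qquad\text{in }\overline O .
\end{equation}

For any small $r$, we can choose $M$ so that (3.3) holds on $\partial O$. On $\{y_1=a\}$ we have $\ell=0$. On $\{y_1=b\}$ and on $\partial B_R$ we use (3.1). The remaining part of $\partial O$ lies in a compact set disjoint from $F$, on which $V_\xi$ has a positive lower bound for $\xi$ near $x_0$.

Let $d$ be a $C^3$ defining function for $\Lambda$, positive in $\Lambda$, with $\nabla d=\nu$ on $\partial\Lambda$. Apply Lemma 2.2 on a neighborhood of $\overline O$, with $\theta_\e$ a smooth nondecreasing function of $d$ which equals $\e$ for $d\le-\e$ and $1$ for $d\ge\e$. By (3.2), if $r$ and then $\e$ are small,
\begin{equation}
(y-p)\cdot\nabla\theta_\e\ge0\qquad\text{in } O .
\end{equation}
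Fix $\xi$ and a number $\delta>0$, and put
$$ V=v_\e-\xi\cdot y+u(\xi)+\delta,\qquad \zeta=(y-p)\cdot\nabla V-V,\qquad P=\ell\psi(\zeta)-MV . $$
For $\e$ small, depending on $\delta$, we have $V>0$ on $\overline O$ and $P<0$ on $\partial O$. When $q=3$ we also have $|\nabla V|^4\le CV$ on $\overline O$, by (3.1). Finally, $|\nabla V|$ is as small as we like on $O$ if $r$, $|\xi-x_0|$ and $\e$ are small, and hence so is the positive part of $\zeta$. In the next paragraph the constants do not depend on $r,M,\xi,\delta$ or $\e$.

Suppose that $P$ has a positive maximum. It is attained in $O$, at a point where $\zeta>0$. Let $L=v_\e^{ij}\partial_i\partial_j$, where $(v_\e^{ij})$ is the inverse of $D^2v_\e$. Then $LV=2$ and $\nabla\zeta=D^2v_\e\,(y-p)$. By (2.2) and (3.4),
$$ L\zeta=2+(y-p)\cdot\nabla\log\det D^2v_\e\ge-C-C|\nabla\zeta| . $$
At the maximum,
$$ \ell\psi'\,\nabla\zeta=M\nabla V-\psi\nabla\ell . $$
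Since $(y-p)\cdot\nabla V\ge\zeta$, it follows that
\begin{align*}
0\ge LP&=\ell\psi''\,(y-p)\cdot\nabla\zeta+\ell\psi'L\zeta+2\psi'\,(y-p)\cdot\nabla\ell-2M\\
&\ge M\Bigl(\frac{\zeta\psi''}{\psi'}-2-C|\nabla V|\Bigr)-C\zeta^2 .
\end{align*}
If $q=4$, the expression in parentheses is $1-C|\nabla V|\ge1/2$. If $q=3$, then $P>0$ gives $V\le C\zeta^3$, so $|\nabla V|\le C\zeta^{3/4}$, and the expression is at least $\frac14\zeta^{1/2}-C\zeta^{3/4}$. As $M\ge1$ and $\zeta$ is small, we have a contradiction in both cases. Thus $P\le0$. Letting $\e\to0$ and then $\delta\to0$ proves (3.3).

Now let $y_*\in F\cap S\cap B_R$. Condition (3.2) is open in $p$, so we may assume $p\ne y_*$. For $y$ near $y_*$, take $\xi=\nabla v(y)$ and
$$ h(\lambda)=\lambda^{-1}V_\xi\bigl(p+\lambda(y-p)\bigr). $$
Then $h\ge0$ and $h(1)=0$, and (3.3) gives $h'\le Ch^{1/q}$ for $\lambda$ near $1$. Hence $h(\lambda)\le C(\lambda-1)^{1+\alpha}$ for $\lambda\ge1$ near $1$. In other words,
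\begin{equation}
v(y+z)-v(y)-z\cdot\nabla v(y)\le C|z|^{1+\alpha}
\end{equation}
when $z$ is a small positive multiple of $y-p$. This holds at every $y$ near $y_*$, so by convexity $v$ is uniformly $C^{1,\alpha}$ along the lines through $p$, near $y_*$. Therefore (3.5) holds for negative multiples too. Repeat the argument with a second point $p'$ satisfying (3.2), not collinear with $p$ and $y_*$. By convexity we obtain (3.5) for all small $z$, and so $v$ is $C^{1,\alpha}$ near $y_*$.
\end{proof}

\begin{lemma}
$v\in C^{1,1/2}_{loc}(G)$.
\end{lemma}

\begin{proof}
We carry out the following argument for all facets $F\subset G$ and all large $R$, first with $q=4$ and then with $q=3$. It shows that $v$ is $C^{1,\alpha}$ near each point of $F\cap B_R$.

If $F$ is a point, or has interior, we apply Lemma 3.1 with a strip containing $\overline B_R$. In the first case (3.2) is easily arranged. In the second we take $p$ in the interior of $F$ and use (2.1).

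Otherwise $F$ is one-dimensional, and we may assume that it is parallel to $e_1$. Let $z$ be a point of its relative interior. At each $y\in F\cap\partial\Lambda$, by (2.1), either $\nu(y)=\pm e_2$, or $y$ is an endpoint of $F$ and $(y-z)\cdot\nu(y)>0$. The sets
$$ K_\pm=\{y\in F\cap\partial\Lambda:\nu(y)=\pm e_2\} $$
are compact and disjoint, so the closure of a sufficiently narrow strip misses one of them. If it misses $K_\mp$, then (3.2) holds with $p=z\mp\eta e_2$ for small $\eta>0$. Cover $F_R$ by finitely many narrow overlapping strips, ordered from right to left. We arrange that the right edge of the first misses $F_R$, that the right edge of each later one lies in the preceding strip, and that no edge meets $F\cap\partial B_R$. Lemma 3.1 then applies to the strips in turn.
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
Write $\Lambda=\{y_2>\varphi(y_1)\}$ near $y_0$. Given $\eta>0$, we have $\varphi''\ge-\eta$ on a small interval. Suppose that $\nabla v$ takes the same value $\xi$ at the boundary points over $s$ and $s+a$ in this interval, where $a>0$. Let $y_2=l(y_1)$ be the line through these points, and put $h=\eta a^2$. Then $\varphi\le l+h/8$ on $[s,s+a]$.

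The convex function $W(y_1,z)=V_\xi(y_1,l(y_1)+z)$ vanishes, with its gradient, on $[s,s+a]\times\{0\}$. By Lemma 3.2, $0\le W\le Ch^{3/2}$ on $[s,s+a]\times[0,3h]$. On the rectangle $[s+\frac a3,s+\frac{2a}3]\times[h,2h]$ we therefore have
$$ |W_{y_1}|\le Ch^{3/2}/a,\qquad |W_z|\le Ch^{1/2}. $$
This rectangle corresponds to a subset of $\Lambda$, so $\det D^2W\ge c>0$ on it. Comparing its area with the area of its image under $\nabla W$ gives $ah\le Ch^2/a$, that is, $1\le C\eta$. Since $C$ does not depend on $\eta$, this is false for small $\eta$.
\end{proof}

\section{The length estimate}

\begin{proposition}
Each $y_0\in\partial\Lambda\cap G$ has a neighborhood in $\partial\Lambda$ on which $\nabla v$ has bounded variation.
\end{proposition}

We first choose coordinates. Let $x_0=\nabla v(y_0)$, let $F$ be the facet containing $y_0$, and translate so that $y_0=0$. Choose a unit vector $e_2$ with $e_2\cdot\nu(0)>0$ as follows.
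\begin{itemize}
\item If $F$ has no interior, we require that the line $\R e_2$ meet $F$ only at $0$.
\item If $F$ has interior, we require that $\R e_2$ pass through the interior of $F$, and meet $F$ in a bounded segment, which is then $[w_*,0]e_2$ for some $w_*<0$.
\end{itemize}
The second choice is possible by (2.1), because $F$ can be unbounded only in the direction normal to $\partial D$ at $x_0$. If $w_*e_2\in\partial\Lambda$, then (2.1) shows that near this point $\partial\Lambda$ is a graph $y_2=w_*+\varphi_*(y_1)$, with $\Lambda$ lying below it. Near $0$ we have $\Lambda=\{y_2>\varphi(y_1)\}$.

We straighten the boundary by writing $y=(s,H(s,w))$. If there is no second graph, we take $H=w+\varphi(s)$. If there is, we take
$$ H=w+\chi(w)\varphi(s)+(1-\chi(w))\varphi_*(s), $$
where $\chi$ is smooth, equal to $1$ near $0$ and to $0$ near $w_*$. Let $[w_-,w_+]$ be a small neighborhood of $\{w:we_2\in F\}$, and let
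$$ U=\{(s,H(s,w)):|s|<2r,\ w_-<w<w_+\}. $$
For small $r$ we have $H_w\ge1/2$ and $U\Subset G$, and on $U$ the function $1_\Lambda$ depends only on $w$.

Put $t_0=x_0\cdot e_2$ and
$$ T(s)=v_{y_2}(s,\varphi(s)). $$
On $\R e_2$ we have $v_{y_2}>t_0$ above $F$ and $v_{y_2}<t_0$ below $F$. So there is $\tau>0$ such that, for all small $r$, we have $v_{y_2}>t_0+2\tau$ on the top of $U$, $v_{y_2}<t_0-2\tau$ on the bottom, and $|T-t_0|<\tau/2$. Let
$$ Q=(-2r,2r)\times(t_0-\tau,t_0+\tau). $$
For $(s,t)\in Q$, the set
$$ I(s,t)=\{y:y_1=s,\ v_{y_2}(y)=t\} $$
is a point or a compact segment in $U$, on which $v$ is affine. Thus $\nabla v$ takes a single value $(X^0(s,t),t)$ on it. The function $X^0$ is continuous, and
\begin{equation}
\nabla v(s,\varphi(s))=\bigl(X^0(s,T(s)),\,T(s)\bigr).
\end{equation}

Set $t_*=t_0$ if $F$ has interior, and $t_*=t_0-\tau$ if it does not. In the first case, for small $r$, every vertical segment of $U$ meets the interior of $F$. So in both cases $T\ge t_*$, and
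\begin{equation}
I(s,t)\cap\overline\Lambda=\emptyset\qquad\text{whenever } t_*<t<T(s).
\end{equation}

Now apply Lemma 2.2 with $\theta_\e$ a smooth function of $w$, which equals $\e$ on any given compact subset of $U\setminus\overline\Lambda$ once $\e$ is small. For small $\e$ we may use
$$ s=y_1,\qquad t=\partial_{y_2}v_\e $$
as coordinates, ranging over $Q$. We regard $X=\partial_{y_1}v_\e$, $Y=y_2$ and $w$ as functions of $(s,t)$, and drop $\e$ from the notation. These functions are $C^3$ and uniformly bounded. As $\e\to0$, $X\to X^0$ locally uniformly, and every limit of $(s,Y(s,t))$ lies in $I(s,t)$. The chain rule gives
\begin{equation}
X_s=(\det D^2v_\e)\,Y_t,\qquad X_t=-Y_s,\qquad Y_t>0 .
\end{equation}
Write $k(s,w)=c_\e\,g(s,H)H_w$, $\theta=\theta_\e(w)$ and $f=f(X,t)$, and define
$$ m=fX_s=k\theta w_t,\qquad A=k\theta w_s,\qquad B=fH_ww_s=f\,(Y_s-H_s). $$
The two expressions for $m$ agree by (2.2). Subscripts on $H$ and $k$ denote partial derivatives in the variables $(s,w)$. The key fact is that $A$ and $B$ have the same sign everywhere.

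We have $m_s-A_t=k_s\theta w_t$. Also $m_t=(fX_t)_s+f_{x_2}X_s$ and $fX_t=-B-fH_s$. Hence
\begin{align}
m_s&=A_t+a_1m,\\
m_t&=-B_s-a_2B+a_3m-a_4,
\end{align}
where
$$ a_1=\frac{k_s}{k},\qquad a_2=\frac{H_{sw}}{H_w},\qquad a_3=\frac{f_{x_2}-f_{x_1}H_s}{f},\qquad a_4=fH_{ss}. $$
The $a_i$ are $C^1$ functions of $(s,t,X,w)$ which do not depend on $\e$. In particular, no derivative of $\theta$ appears in them.

\begin{lemma}
Let $Q'\Subset Q$. There is a constant $C$, independent of $\e$, such that $\int_{Q'}(w_s^2+\theta w_t^2)\le C$ and
\begin{equation}
\int|A|\,(\phi_{tt}+a_3\phi_t)+\int|B|\,\bigl(\phi_{ss}+(a_1-a_2)\phi_s\bigr)\le C
\end{equation}
for all $\phi\in C_c^\infty(Q')$ with $0\le\phi\le1$.
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(Q)$ with $0\le\eta\le1$ and $\eta=1$ on $Q'$. Multiply (4.5) by $\eta^2w$ and integrate by parts. Since $w$ is bounded,
$$ \int\eta^2(mw_t+Bw_s)\le C\int\eta\,(1+m+|B|). $$
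We have $m^2\le Cmw_t$ and $B^2\le CBw_s$, so the right side can be absorbed. As $Q'$ is arbitrary, the function
$$ E=1+w_s^2+\theta w_t^2 $$
is bounded in $L^1_{loc}(Q)$, uniformly in $\e$.

By (4.3), the derivatives of the $a_i$, regarded as functions on $Q$, satisfy
$$ |(a_i)_s|\le C(1+|w_s|+\theta w_t),\qquad |(a_i)_t|\le C(1+|w_s|+w_t). $$
Both $m$ and $A$ carry a factor $\theta$, so
\begin{equation}
|(a_i)_s|\,(1+m+|B|)+|(a_i)_t|\,(m+|A|)\le CE .
\end{equation}
Equate the $t$ derivative of (4.4) with the $s$ derivative of (4.5). In the result, use (4.4) and (4.5) once more to eliminate $m_s$ and $m_t$. With (4.7), this gives
$$ \bigl|A_{tt}-a_3A_t+B_{ss}+(a_2-a_1)B_s\bigr|\le CE . $$
We multiply the expression inside the absolute value by $\operatorname{sgn}A=\operatorname{sgn}B$. Kato's inequality in one variable states that $|A|_{tt}\ge(\operatorname{sgn}A)A_{tt}$ and $|B|_{ss}\ge(\operatorname{sgn}B)B_{ss}$ in the sense of distributions. Using (4.7) again, we find that
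$$ |A|_{tt}-(a_3|A|)_t+|B|_{ss}+\bigl((a_2-a_1)|B|\bigr)_s+CE $$
is a nonnegative distribution. Its value on $\phi$ is at most its value on $\eta$, which is bounded independently of $\e$. This proves (4.6).
\end{proof}

\begin{lemma}
On the open set $\{(s,t)\in Q:t_*<t<T(s)\}$, we have $A\to0$ and $X_s\to0$ in $L^1_{loc}$. In particular, $X^0$ is constant on each horizontal segment in this set.
\end{lemma}

\begin{proof}
By (4.2), on a compact subset we have $\theta=\e$ for small $\e$. There $|A|\le C\e|w_s|$ and $0\le X_s\le C\e w_t$. The integral of $|w_s|$ is bounded by Lemma 4.1. The integral of $w_t$ is bounded because $w$ is bounded and increasing in $t$.
\end{proof}

\begin{proof}[Proof of Proposition 4.1]
Let $\Cc$ be the set of $(s,t)$ for which there exist $s',s''$ with
$$ -r<s'<s<s''<r,\qquad \max\{T(s'),T(s'')\}<t<T(s). $$
This set is open, is relatively compact in $Q$, and is contained in the set of Lemma 4.2. Let $N(t)\le\infty$ be the number of components of its horizontal slice at height $t$. Along any finite increasing sequence of points in $(-r,r)$, the function $T-t$ changes sign at most $2N(t)+2$ times. Hence the total variation of $T$ on $(-r,r)$ satisfies
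\begin{equation}
\operatorname{Var}T\le\int_{t_0-\tau}^{t_0+\tau}\bigl(2N(t)+2\bigr)\,dt .
\end{equation}

Each component $(s^-,s^+)$ of a slice is a component of $\{T>t\}$, with $T(s^\pm)=t$. By Lemma 4.2 and (4.1),
\begin{equation}
\nabla v(s^-,\varphi(s^-))=\nabla v(s^+,\varphi(s^+)).
\end{equation}
If $\varphi''(0)\ge0$, then Proposition 3.1 shows that $\Cc$ is empty for small $r$, and so $\operatorname{Var}T<\infty$.

Suppose now that $\varphi''(0)<0$, and take $r$ so small that $\varphi''\le-\kappa<0$ on $(-2r,2r)$. We pass to the limit in (4.6) for $\phi$ supported in $\Cc$.

By (4.9), the chord joining the two boundary points lies in a facet. Write this chord as $y_2=l(y_1)$. Only countably many facets have interior. So for all but countably many $t$, and for every component of the slice, $I(s,t)$ is the single point $(s,l(s))$ when $s^-<s<s^+$. It follows that $Y\to Y^0$ boundedly and almost everywhere in $\Cc$, where $Y^0(s,t)=l(s)$ is affine on each component.

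We claim that $Y_s\to Y^0_s$ strongly in $L^2_{loc}(\Cc)$. Weak convergence follows from Lemma 4.1. By (4.3),
$$ Y_s^2\le X_sY_t-X_tY_s=(YX_s)_t+(YY_s)_s . $$
For $0\le\phi\in C_c^\infty(\Cc)$, Lemma 4.2 then gives
\begin{align*}
\limsup_{\e\to0}\int\phi Y_s^2&\le\lim_{\e\to0}\Bigl(-\int\phi_tYX_s+\frac12\int\phi_{ss}Y^2\Bigr)\\
&=\frac12\int\phi_{ss}(Y^0)^2=\int\phi\,(Y^0_s)^2,
\end{align*}
where the last step uses $Y^0_{ss}=0$. This proves the claim.

On each chord $|l-\varphi|\le Cr^2$, so for small $r$ the chords lie in the region where $H=w+\varphi(s)$. Therefore
$$ B\to B^0=f(X^0,t)\,\bigl(l'-\varphi'(s)\bigr)\qquad\text{in } L^2_{loc}(\Cc). $$
The coefficient $a_1-a_2$ converges boundedly and almost everywhere to its value $a^0$ at $w=l-\varphi$. Since $A\to0$, we conclude from (4.6) that
\begin{equation}
\int|B^0|\,(\phi_{ss}+a^0\phi_s)\le C\qquad\text{for all }\phi\in C_c^\infty(\Cc),\ 0\le\phi\le1 .
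\end{equation}

On each component, $f(X^0,t)$ and $l'$ are constant. So $a^0|B^0|$ is Lipschitz in $s$, with a uniform constant, and the second term in (4.10) is bounded independently of $\phi$. By the mean value theorem and the strict concavity of $\varphi$, the function $B^0$ has exactly one zero $\sigma$ in the component. As $B^0_{ss}$ is uniformly bounded,
$$ |B^0|_{ss}\ge2\kappa\,\bigl(\min_{\overline D}f\bigr)\,\delta_\sigma-C\qquad\text{on }(s^-,s^+). $$
Thus (4.10) implies
$$ \int\sum_\sigma\phi(\sigma,t)\,dt\le C, $$
where the sum has one term for each component of the slice. Letting $\phi$ increase to $1_{\Cc}$, we obtain $\int N(t)\,dt<\infty$. By (4.8), $T$ has bounded variation in this case also.

It remains to consider $v_{y_1}$. The function
$$ s\mapsto v(s,\varphi(s))=\max_{x\in\overline D}\,\bigl(x_1s+x_2\varphi(s)-u(x)\bigr) $$
is semiconvex, so its derivative $v_{y_1}+T\varphi'$ has bounded variation. Hence so does $v_{y_1}(s,\varphi(s))$.
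\end{proof}

\section{The singular set}

\begin{proof}[Proof of Theorem 1.1 i) and iii)]
For i), it is enough to consider a compact set $K\subset\Sigma\cap D$, where $D$ is a disk as in section 2. By Lemma 2.1, $K$ is the image under $\nabla v$ of $\{y\in\partial\Lambda:\nabla v(y)\in K\}$, which is a compact subset of $\partial\Lambda\cap G$. This subset is covered by finitely many of the arcs given by Proposition 4.1.

For iii), take $D=\Omega$. The continuous map $\nabla v$ is the inverse of $\nabla u$. Since $G=\R^2$, finitely many of the arcs cover all of $\partial\Lambda$, and $\Sigma\subset\nabla v(\partial\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1 ii)]
Let $x_0\in\Sigma\setminus J$, and let $D$ be a small disk about $x_0$. By Lemma 2.1, the corresponding facet is a single point $y_0\in\partial\Lambda$. We use the notation of section 4. Any $e_2$ with $e_2\cdot\nu(y_0)>0$ is allowed, and $T>t_*$. Let
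$$ Z=\{s\in(-r,r):\nabla v(s,\varphi(s))\notin J\}. $$

We claim that if $s_0\in Z$, then $T$ takes values less than $T(s_0)$ arbitrarily close to $s_0$, on each side. Otherwise $T\ge T(s_0)$ on the closed interval between $s_0$ and some $s_1\ne s_0$. By Lemma 4.2, $X^0(s_1,t)=X^0(s_0,t)$ for $t_*<t<T(s_0)$, and by continuity this holds for $t=T(s_0)$. The facet through $(s_0,\varphi(s_0))$ then contains $I(s_1,T(s_0))$, and so is not a single point. This contradicts $s_0\in Z$.

Applying the claim to $s_0=0$, we see that $\Cc$ is nonempty for every small $r$. By (4.9) and Proposition 3.1, the curvature of $\partial\Lambda$ at $y_0$ is negative.

Since $T$ is continuous and has bounded variation, almost all of its level sets are finite, by Banach's indicatrix theorem. If $s_0\in Z$ lies in a finite level set, the claim shows that $s_0$ is a strict local maximum of $T$. There are only countably many such points. Hence $T(Z)$ has measure zero.

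If $W$ is a small enough neighborhood of $x_0$, then $\partial u(W)\cap\partial\Lambda$ lies in the arc $|s|<r$. So we have shown that the projection of $(\Sigma\setminus J)\cap W$ onto $\R e_2$ has measure zero. After shrinking $W$, the same is true for a second, independent choice of $e_2$. By the area formula, a Borel subset of a curve of finite length with null projections in two independent directions has $\Hm^1$ measure zero. Countably many such $W$ cover $\Sigma\setminus J$.
\end{proof}

\section{Examples}

The first example is a variation on the classical singular solutions of Heinz and Lewy.

\begin{proof}[Proof of Theorem 1.2]
Choose $\beta\in C_c^\infty(-\frac12,\frac12)$ with $-1<\beta\le1$ and $\int\beta=0$, such that $K=\{\beta=1\}$ is a Cantor set of positive length. Let $\beta_1(s)=\int_{-\infty}^s\beta$ and $\beta_2(s)=\int_{-\infty}^s\beta_1$, and put
$$ \omega(s,t)=\tfrac12s^2-\beta_2(s)\beta(t),\qquad \gamma(s,t)=\tfrac12t^2-\beta(s)\beta_2(t). $$
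Then $\omega_{ss}=\gamma_{tt}=1-\beta(s)\beta(t)$ is nonnegative, and vanishes exactly on $K\times K$. For $(s,t,z)\in\R\times\R\times\R^{n-2}$, let
$$ \Phi(s,t,z)=(\omega_s,t,z),\qquad \Psi(s,t,z)=(s,\gamma_t,z). $$
These are smooth homeomorphisms of $\R^n$ with the same Jacobian. They are the identity when $(s,t)$ is outside the square $[-\frac12,\frac12]^2$. Let $\Omega$ be a smooth bounded convex domain each of whose nonempty slices $\{z=\text{const}\}$ contains this square, for example a product of balls with its edge rounded. Then $\Psi\circ\Phi^{-1}$ is a measure preserving homeomorphism of $\Omega$.

Define
$$ c(x,y)=-x\cdot y+\omega(y_1,x_2)+\gamma(y_1,x_2). $$
The maps $y\mapsto-D_xc$ and $x\mapsto-D_yc$ are shears, hence diffeomorphisms. Write $x'',y''$ for the last $n-2$ coordinates, and put
\begin{align*}
u(x)&=\max_s\,\bigl(x_1s-\omega(s,x_2)\bigr)+\tfrac12|x''|^2,\\
v(y)&=\max_t\,\bigl(y_2t-\gamma(y_1,t)\bigr)+\tfrac12|y''|^2 .
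\end{align*}
Then $u(x)+v(y)\ge-c(x,y)$, with equality precisely when
$$ x_1=\omega_s(y_1,x_2),\qquad y_2=\gamma_t(y_1,x_2),\qquad x''=y'', $$
that is, when $y=\Psi\circ\Phi^{-1}(x)$. Integrating against any transport plan shows that $\Psi\circ\Phi^{-1}$ is the unique optimal map.

The first component of this map at $\Phi(s,t,z)$ is $s$. Since $\partial_s\Phi=0$ when $s,t\in K$, the map is not differentiable at any point of
$$ \{(s-\beta_1(s),t,z)\in\Omega:s,t\in K\}. $$
This set is the union of uncountably many disjoint Borel sets of positive $\Hm^{n-1}$ measure, one for each $s\in K$. So it is not $\sigma$-finite.
\end{proof}

Finally, we return to the quadratic cost in the plane. Fix $0<\alpha<1$, let $N$ be a large integer, and put $h=N^{-1-\alpha}$. In polar coordinates, take
$$ \Omega=D=B_1,\qquad \Lambda=\{1+h\cos N\vartheta<|y|<2\}, $$
with uniform probability densities. These targets are smooth, and uniformly of class $C^{1,\alpha}$.

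By reflection symmetry and monotonicity, $\nabla v$ maps the sector $0\le\vartheta\le\pi/N$ into itself. It maps the segment from $0$ to $y^*=(1+h,0)$ onto a segment $[0,\lambda]\times\{0\}$. The first segment is disjoint from $\Lambda$, so $[0,\lambda)\times\{0\}\subset\Sigma$ by Lemma 2.1. For $y$ in the sector with $1-h\le|y|\le1$, and $N$ large, monotonicity gives
$$ \tfrac12h\,|\nabla v(y)|\le\nabla v(y)\cdot(y^*-y)\le\nabla v(y^*)\cdot(y^*-y)\le3h\lambda . $$
Thus $\Lambda\cap B_1$, whose area is at least $ch$, is mapped into $\overline B_{6\lambda}$, and so $\lambda\ge c\sqrt h$. By symmetry $\Sigma$ contains $N$ such segments, and
$$ \Hm^1(\Sigma)\ge cN^{(1-\alpha)/2}. $$
The length is finite for each $N$ by Theorem 1.1, but it has no bound in terms of the $C^{1,\alpha}$ geometry of $\Lambda$.

\begin{thebibliography}{CLLLW}

\bibitem[AC]{AC} E. Andriyanova and S. Chen, \emph{Boundary $C^{1,\alpha}$ regularity of potential functions in optimal transportation with quadratic cost}, Anal. PDE \textbf{9} (2016), 1483--1496.

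\bibitem[B]{B} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem[BK]{BK} H. Brezis and D. Kinderlehrer, \emph{The smoothness of solutions to nonlinear variational inequalities}, Indiana Univ. Math. J. \textbf{23} (1974), 831--844.

\bibitem[C]{C} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992), 99--104.

\bibitem[CL]{CL} S. Chen and J. Liu, \emph{Regularity of singular set in optimal transportation}, arXiv:2210.13841.

\bibitem[CLL]{CLL} S. Chen, Y. Li and J. Liu, \emph{Optimal (partial) transport to non-convex polygonal domains}, arXiv:2311.15655.

\bibitem[CLLLW]{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, \emph{Hausdorff dimension of the singular set in optimal transport}, arXiv:2610.28228.

\bibitem[DF]{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{121} (2015), 81--112.

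\bibitem[F1]{F1} A. Figalli, \emph{Regularity properties of optimal maps between nonconvex domains in the plane}, Comm. Partial Differential Equations \textbf{35} (2010), 465--479.

\bibitem[F2]{F2} A. Figalli, \emph{The Monge-Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem[FK]{FK} A. Figalli and Y.-H. Kim, \emph{Partial regularity of Brenier solutions of the Monge-Amp\`ere equation}, Discrete Contin. Dyn. Syst. \textbf{28} (2010), 559--565.

\bibitem[G]{G} M. Goldman, \emph{A variational approach to regularity theory in optimal transportation}, arXiv:1907.05627.

\bibitem[K]{K} T. Kato, \emph{Schr\"odinger operators with singular potentials}, Israel J. Math. \textbf{13} (1972), 135--148.

\bibitem[KM]{KM} J. Kitagawa and R. J. McCann, \emph{Free discontinuities in optimal transport}, Arch. Ration. Mech. Anal. \textbf{232} (2019), 1505--1541.

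\bibitem[KMW]{KMW} Y.-H. Kim, R. J. McCann and M. Warren, \emph{Pseudo-Riemannian geometry calibrates optimal transportation}, Math. Res. Lett. \textbf{17} (2010), 1183--1197.

\bibitem[McR]{McR} R. J. McCann and A. Rakshit, \emph{Discontinuities in optimal transport between nonconvex domains}, arXiv:2611.03950.

\bibitem[MR]{MR} C. Mooney and A. Rakshit, \emph{Sobolev regularity for optimal transport maps of nonconvex planar domains}, SIAM J. Math. Anal. \textbf{56} (2024).

\bibitem[RS]{RS} A. Rakshit and A. Sen, \emph{On the planar optimal transport problem}, arXiv:2611.28490.

\bibitem[W]{W} M. Warren, \emph{Calibrations associated to Monge-Amp\`ere equations}, Trans. Amer. Math. Soc. \textbf{362} (2010), 3947--3962.

\bibitem[Y]{Y} Y. Yu, \emph{Singular set of a convex potential in two dimensions}, Comm. Partial Differential Equations \textbf{32} (2007), 1883--1894.

\end{thebibliography}
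\end{document}
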